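\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}

\swapnumbers
\theoremstyle{definition}
\newtheorem{Def}{Definition}[subsection]
\theoremstyle{plain}
\newtheorem{Pro}[Def]{Proposition}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{The}[Def]{Theorem}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem*{The*}{Theorem}
\newtheorem*{Cor*}{Corollary}
\newtheorem*{Pro*}{Proposition}

\newcommand{\Zl}{\overline{\mathbb Z}_\ell}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Coef}{Coef}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}
\newcommand{\bG}{\mathbf G}\newcommand{\bM}{\mathbf M}
\newcommand{\bS}{\mathbf S}\newcommand{\bP}{\mathbf P}
\newcommand{\hG}{\widehat{\mathbf G}}\newcommand{\hM}{\widehat{\mathbf M}}
\newcommand{\hT}{\widehat{\mathbf T}}
\newcommand{\sG}{\mathsf G}\newcommand{\sM}{\mathsf M}
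\newcommand{\sH}{\mathsf H}\newcommand{\sL}{\mathsf L}
\newcommand{\sP}{\mathsf P}\newcommand{\sQ}{\mathsf Q}
\newcommand{\sU}{\mathsf U}\newcommand{\sV}{\mathsf V}
\newcommand{\sT}{\mathsf T}\newcommand{\sN}{\mathsf N}
\newcommand{\sS}{\mathsf S}\newcommand{\cM}{\mathcal M}

\title[A Jordan decomposition for depth zero $\ell$-blocks]
{A Jordan decomposition for the depth zero $\ell$-blocks of $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be an arbitrary reductive $p$-adic group. We split its category of depth
zero representations over $\Zl$ or $\Ql$ according to tame inertial parameters.
When the centralizer of a parameter lies in the dual of an unramified twisted
Levi subgroup $M$, we prove that the corresponding factor is equivalent to a
product of factors for pure inner forms of $M$. This is the $p$-adic counterpart
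of the Bonnaf\'e--Rouquier theorem. For instance, every depth zero $\ell$-block
of an unramified unitary group is equivalent to a unipotent block.

\medskip\noindent\textsc{R\'esum\'e.}
Pour un groupe r\'eductif $p$-adique quelconque, nous scindons la cat\'egorie de
niveau z\'ero sur $\Zl$ ou $\Ql$ selon les param\`etres inertiels mod\'er\'es.
Lorsque le centralisateur d'un param\`etre est contenu dans le dual d'un Levi
tordu non ramifi\'e $M$, le facteur associ\'e est \'equivalent \`a un produit de
facteurs de formes int\'erieures pures de $M$. C'est l'analogue $p$-adique du
th\'eor\`eme de Bonnaf\'e et Rouquier.
\end{abstract}

\maketitle

\section*{Introduction}

Consider a connected reductive group $\bG$ over a non-archimedean local field $k$
of residue characteristic $p$, and its group of points $G=\bG(k)$. Fix a prime
$\ell\ne p$, and let $\Lambda$ be $\Zl$ or $\Ql$. This paper is about the category
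$\Rep^0_\Lambda(G)$ of smooth $\Lambda G$-modules of depth zero.

\bigskip

When $\bG$ splits over an unramified extension, Lanard \cite{Lan18} wrote this
category as a product of factors $\Rep^\phi_\Lambda(G)$ indexed by tame inertial
parameters. He also showed that $\Rep^\phi_\Lambda(G)$ is equivalent to a factor
for a Levi subgroup $\bM$ of a $k$-parabolic subgroup, provided that the
centralizer $C_{\hG}(\phi)$ lies in $\hM$. This gives no information on discrete
parameters. The decomposition was refined in \cite{Lan21a}, and the unipotent
factor $\Rep^1_{\Zl}(G)$ of a simply connected group was cut into blocks, for most
$\ell$, in \cite{Lan23}. For tamely ramified groups, inertial parameters are
attached to depth zero representations in \cite{DaL,CDT}, and compared with those
of Fargues and Scholze in \cite{CF}.

\bigskip

Dat's functoriality principle \cite{Dat17} suggests that $\Rep^\phi_\Lambda(G)$
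should be described by the unipotent representations of a group dual to
$C_{\hG}(\phi)$. He proved this for general linear groups in \cite{Dat18}, by gluing
along the building the Morita equivalences that Bonnaf\'e and Rouquier \cite{BR}
had obtained for finite groups. The hope of extending this to other groups is
expressed in \cite{Lan21b}. In characteristic zero such comparisons can be
approached through Hecke algebras, see for example \cite{HSX}. Over $\Zl$, the only
other case we know of is that of regular supercuspidal blocks, studied in
\cite{Fu}. Dat and Fintzen \cite{DF} have since reduced positive depth to depth
zero for tame groups, which makes the depth zero question the remaining step.

\bigskip

We first remove the ramification hypothesis from Lanard's decomposition. This is a
mild extension of the works above. The set $\Phi_\Lambda(\bG)$ of tame inertial
parameters is defined in \ref{defparam} and interpreted in the appendix.

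\begin{The*}
For every connected reductive $k$-group $\bG$,
\[\Rep^0_\Lambda(G)=\prod_{\phi\in\Phi_\Lambda(\bG)}\Rep^\phi_\Lambda(G),\]
compatibly with parabolic induction and restriction.
\end{The*}

Our main result replaces the rational Levi subgroup of \cite{Lan18} by an
\emph{unramified twisted Levi subgroup}, that is, a $k$-subgroup $\bM$ which becomes
a Levi factor of a parabolic subgroup over an unramified extension. The stabilizer
$\bM_m$ of a point $m\in(\bG/\bM)(k)$ is a pure inner form of $\bM$, and a parameter
$\psi$ of $\bM$ defines a parameter $\psi_m$ of $\bM_m$.

\begin{The*}
Let $\bG$ be any connected reductive $k$-group, $\bM$ an unramified twisted Levi
subgroup, $\psi\in\Phi_\Lambda(\bM)$, and $\phi$ the image of $\psi$ in
$\Phi_\Lambda(\bG)$. Suppose that $C_{\hG}(\phi)\subseteq\hM$ or, more generally, that
$\psi$ is $\bG$-regular in the sense of \ref{defreg}. Then there is a
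$\Lambda$-linear equivalence
\[\prod_{m\in G\backslash(\bG/\bM)(k)}\Rep^{\psi_m}_\Lambda(M_m)
\ \overset{\sim}{\longrightarrow}\ \Rep^\phi_\Lambda(G).\]
The index set is $\ker(H^1(k,\bM)\to H^1(k,\bG))$.
\end{The*}

Nothing is assumed about $p$, $\ell$, the characteristic of $k$ or the ramification
of $\bG$, and $\bG$ need not be quasi-split. By linearity the theorem also holds
over $\overline{\mathbb F}_\ell$. If $\bM$ is a Levi factor of a $k$-parabolic
subgroup, there is one factor and we recover an equivalence as in \cite{Lan18}. If
$\bG=GL_n$, there is again one factor and we recover one as in \cite{Dat18}.

\begin{Cor*}
\begin{enumerate}
\item For every $\bG$ and $\phi$, the category $\Rep^\phi_\Lambda(G)$ is equivalent to
a product of factors attached to quasi-isolated parameters of unramified twisted
Levi subgroups.
\item If $\bG$ splits over an unramified extension and $C_{\hG}(\phi)$ is a Levi
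subgroup of $\hG$, then $\Rep^\phi_\Lambda(G)$ is equivalent to a product of
unipotent categories $\Rep^1_\Lambda(M_m)$, where $\hM_m=C_{\hG}(\phi)$.
\item In particular, every depth zero $\ell$-block of $G$ is equivalent to a
unipotent $\ell$-block when $\bG$ is an inner form of $GL_n$ or of an unramified
unitary group. The same holds for inner forms of unramified symplectic and special
orthogonal groups if $p=2$ or $\ell=2$.
\end{enumerate}
\end{Cor*}

We do not reach the full reduction to unipotent blocks. It would require treating
non-central quasi-isolated parameters, and we neither construct equivalences for
endoscopic groups that are not twisted Levi subgroups, nor extend ours to the
normalizer of $\bM$ as is done for finite groups in \cite{BDR}. We also do not
study the compatibility of our equivalence with the Langlands correspondence.

\bigskip

The overall plan, gluing bimodules by means of coefficient systems, is Dat's, and an
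index set of the same shape appears in \cite{DF}. The difficulty is to compare the
bimodules at neighbouring facets in a transitive way. For $GL_n$, Dat does this with
the change of parabolic theorem of \cite{BDR}. Here we keep one parabolic subgroup
fixed and characterize the comparison map by its restriction to a single closed
subvariety. Transitivity then follows from base change.

Section 1 proves the decomposition. Section 2 constructs a Morita equivalence at
each facet, and Section 3 the comparison maps. Section 4 assembles the equivalence
and derives its consequences.

\tableofcontents

\section*{Notations}

We write $W_k\supset I_k\supset P_k$ for the Weil, inertia and wild inertia groups,
$K$ for the completed maximal unramified extension of $k$, and $F$ for the Frobenius.
Bold letters denote groups over $k$ or $K$. Sans serif letters denote groups over
the residue field of $K$, identified with their points.

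The reduced building $BT$ of $G$ is the set of $F$-fixed points in the reduced
building $BT(K)$. For facets of $BT$, the relation $\tau\le\sigma$ means that $\tau$
is a face of $\sigma$. The parahoric subgroup $G_\sigma^\circ$ has pro-$p$ radical
$G_\sigma^+$, and $\sG_\sigma=G_\sigma^\circ(K)/G_\sigma^+(K)$ is connected reductive
with $\sG_\sigma^F=G_\sigma^\circ/G_\sigma^+$. Elements of $\Lambda\sG_\sigma^F$ are
inflated to distributions on $G_\sigma^\circ$, and the unit becomes $e_\sigma^+$. If
$\tau\le\sigma$, the image of $G_\sigma^\circ(K)$ in $\sG_\tau$ is an $F$-stable
parabolic subgroup with reductive quotient $\sG_\sigma$.

Let $\sL\sU$ be a parabolic subgroup of a connected reductive group $\sH$, with $\sL$
$F$-stable. Its Deligne--Lusztig variety is
\[Y_\sU=\{g\sU\in\sH/\sU\ :\ g^{-1}F(g)\in\sU\cdot F(\sU)\}.\]
The group $\sL^F$ acts freely on the right, and $\sH^F$ acts on the left with
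stabilizers that are $p$-groups. The induced map on characters is $R_\sL^\sH$. We
put $H_c(Y)=\bigoplus_iH^i_c(Y,\Zl)$, and we trivialize Tate twists once and for all.

\section{The decomposition for an arbitrary group}

We describe parameters directly in terms of $\bG$, so that ramification plays no
role, and then attach idempotents to them.

\subsection{Pairs and parameters}

Let $\mu\simeq I_k/P_k$ be the limit, under the norm maps, of the multiplicative
groups of the finite extensions of the residue field of $k$. For a maximal
$K$-split torus $\bS$ of $\bG_K$, let $D(\bS)$ be the group of continuous characters
$X_*(\bS)\otimes\mu\to\Ql^\times$ of finite order. A \emph{pair} is a couple
$(\bS,s)$ with $s\in D(\bS)$. We write $W$ for the Weyl group of $\bS$ in $\bG_K$ and
$W_s$ for the stabilizer of $s$. We let $s_\Lambda$ be the prime-to-$\ell$ part of $s$
if $\Lambda=\Zl$, and $s$ itself if $\Lambda=\Ql$.

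Both $\bG(K)$ and $F$ act on pairs. A pair fixed by $F$ is called \emph{rational}.
Its torus is then defined over $k$, and $s$ amounts to a character of $\sS^F$, where
$\sS$ is the reduction of $\bS$ \cite[\S5]{DL}. We use the same language for
maximal tori over the residue field.

\begin{Def}\label{defparam}
Let $\Phi_\Lambda(\bG)$ be the finite set of $F$-stable $\bG(K)$-orbits of pairs
$(\bS,s)$ such that $s=s_\Lambda$. A rational pair $(\bS,s)$ has \emph{type} $\phi$
if $(\bS,s_\Lambda)\in\phi$.
\end{Def}

\subsection{Idempotents on the building}\label{seclift}

We use the following facts, see \cite[\S2]{DeB} and \cite[Ch.~8]{KP}. If the
apartment of $\bS$ in $BT(K)$ contains $\sigma$, then $\sS$ is a maximal torus of
$\sG_\sigma$ with the same cocharacters. Its roots and coroots are among those of
$\bS$ in $\bG_K$. Every maximal torus of $\sG_\sigma$ has such a lift, unique up to
$G_\sigma^+(K)$-conjugacy. An $F$-stable one has a lift defined over $k$, unique up
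to $G_\sigma^+$-conjugacy.

A rational pair $(\sT,\theta)$ of $\sG_\sigma$ therefore has a well-defined type,
which depends only on its geometric conjugacy class. Let $e_{\sigma,\phi}$ be the
central idempotent that selects the constituents of the $R_\sT^{\sG_\sigma}\theta$
of type $\phi$. By \cite[6.3, 7.7]{DL} these idempotents are orthogonal with sum
$e_\sigma^+$. By \cite{BM} they lie in $\Lambda\sG_\sigma^F$. Clearly
$ge_{\sigma,\phi}g^{-1}=e_{g\sigma,\phi}$ for $g\in G$.

\begin{Lem}\label{lemcoh}
If $\tau\le\sigma$, then
$e_{\tau,\phi}e_\sigma^+=e_\sigma^+e_{\tau,\phi}=e_{\sigma,\phi}$.
\end{Lem}

\begin{proof}
The regular character is a linear combination of Deligne--Lusztig characters
\cite[7.5]{DL}. Hence the character of $\Ql\sG_\sigma^Fe_{\sigma,\phi}$ is a
combination of the $R_\sS^{\sG_\sigma}\theta$ with $(\bS,\theta)$ of type $\phi$.
Harish-Chandra induction turns this module into $\Ql\sG_\tau^Fe_{\sigma,\phi}$, and
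$R_\sS^{\sG_\sigma}\theta$ into $R_\sS^{\sG_\tau}\theta$. Thus
$e_{\tau,\phi}e_{\sigma,\phi}=e_{\sigma,\phi}$ for every $\phi$. The lemma follows by
orthogonality, since $e_{\tau,\phi}$ is central.
\end{proof}

\subsection{Coefficient systems}

Let $\Coef(G)$ be the category of $G$-equivariant systems of $\Lambda$-modules
$(V_\sigma)_{\sigma\subset BT}$, with transitive maps $V_\sigma\to V_\tau$ for
$\tau\le\sigma$, such that $G_\sigma^+$ acts trivially on $V_\sigma$ and
$V_\sigma\to e_\sigma^+V_\tau$ is bijective. The main theorem of \cite{Lan21b}, which
builds on \cite{MS}, gives the following for the system $(e_\sigma^+)$.

\begin{The}[Lanard]\label{thecoef}
For every connected reductive $\bG$, the functor $V\mapsto(e_\sigma^+V)_\sigma$ is an
equivalence from $\Rep^0_\Lambda(G)$ to $\Coef(G)$.
\end{The}

Let $\Coef^\phi(G)$ consist of the systems on which every $e_{\sigma,\phi}$ acts as
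the identity, and let $\Rep^\phi_\Lambda(G)$ be the corresponding category of
representations. When $\bG$ is $K$-split, these are the categories of \cite{Lan18}.

\begin{The}\label{thedec}
We have $\Rep^0_\Lambda(G)=\prod_\phi\Rep^\phi_\Lambda(G)$. Let $\bP$ be a
$k$-parabolic subgroup with Levi factor $\bM$. Then the Jacquet functor $r_P^G$ sends
$\Rep^\phi_\Lambda(G)$ into $\prod_{\psi\mapsto\phi}\Rep^\psi_\Lambda(M)$, and parabolic
induction sends $\Rep^\psi_\Lambda(M)$ into $\Rep^\phi_\Lambda(G)$ if $\psi\mapsto\phi$.
\end{The}

\begin{proof}
By Lemma \ref{lemcoh}, each object of $\Coef(G)$ is functorially the direct sum of
the systems $(e_{\sigma,\phi}V_\sigma)_\sigma$. For the rest we argue as in
\cite[\S4.4]{Lan18}. Both functors preserve depth zero. For $\sigma$ in an apartment
of $M$, the module $r_P^G(V)^{M_\sigma^+}$ is the Harish-Chandra restriction of
$V^{G_\sigma^+}$ \cite[Prop.~3.1 and 6.2]{Dat09}. Harish-Chandra functors respect
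types, as in the proof of Lemma \ref{lemcoh}. This proves the statement on $r_P^G$,
and the other one follows by adjunction.
\end{proof}

\section{Twisted Levi subgroups}

We now fix an unramified twisted Levi subgroup $\bM$, a $K$-parabolic subgroup $\bP$
with Levi factor $\bM_K$, and $\psi\in\Phi_\Lambda(\bM)$ with image $\phi$. The aim of
this section is to relate $\psi$ and $\phi$ at a single facet.

\subsection{Regular parameters}

Put $\cM=(\bG(K)/\bM(K))^F=(\bG/\bM)(k)$. For $m=g\bM(K)\in\cM$, the group
$\bM_m=g\bM g^{-1}$ is defined over $k$, and $M_m$ is the stabilizer of $m$ in $G$. The
parameter $\psi_m=g\psi$ and the $K$-parabolic subgroup $\bP_m=g\bP g^{-1}$ depend only
on $m$. We say that a rational pair $(\bS,s)$ \emph{belongs to} $m$ if
$\bS\subseteq\bM_m$ and $(\bS,s_\Lambda)\in\psi_m$.

\begin{Def}\label{defreg}
The parameter $\psi$ is \emph{$\bG$-regular} if the following hold.
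\begin{enumerate}
\item[(R1)] For $(\bS,s)\in\psi$, each root $a$ of $\bS$ in $\bG_K$ with
$s\circ a^\vee=1$ is a root of $\bM_K$.
\item[(R2)] Each rational pair of type $\phi$ belongs to exactly one $m\in\cM$.
\end{enumerate}
\end{Def}

This plays the role of the condition $C^\circ(s)C(s)^F\subseteq\sL^*$ for finite
groups. We write $W_{\bM}\subseteq W$ for the Weyl group of $\bM_K$.

\begin{Lem}\label{lemreg}
Let $(\bS,s)\in\psi$. Then $\psi$ is $\bG$-regular in each of the following cases.
\begin{enumerate}
\item $W_s\subseteq W_{\bM}$. By the appendix, this holds if
$C_{\hG}(\phi)\subseteq\hM$.
\item Condition {\rm(R1)} holds, $(\bS,s)$ is rational, $W_s\cap W_{\bM}$ is normal in
$W_s$, and $F$ fixes only the identity of $A=W_s/(W_s\cap W_{\bM})$.
\end{enumerate}
\end{Lem}

\begin{proof}
If $s\circ a^\vee=1$, the reflection in $a$ fixes $s$. So (R1) also holds in the first
case. Let $h(\bS,s)$ be a rational pair in $\phi$, with $h\in\bG(K)$. The cosets
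$g\bM(K)$ such that $h(\bS,s)\in g\psi$ form the $F$-stable set $hW_s/(W_s\cap W_{\bM})$,
and we must show that it has one fixed point. In the first case it is a singleton.
In the second, $F$ acts on it by $a\mapsto uF(a)$, where $u\in A$ is the image of
$h^{-1}F(h)$. The map $a\mapsto aF(a)^{-1}$ is injective on the finite group $A$, so it
takes the value $u$ exactly once.
\end{proof}

\emph{From here to the end of Section 3, $\Lambda=\Zl$ and $\psi$ is $\bG$-regular.}

\subsection{The building of a twisted Levi subgroup}

The apartments of the tori $\bS\subseteq\bM_{m,K}$ form an $F$-stable subcomplex of
$BT(K)$. Its set of fixed points $BT_m$ is a subcomplex of $BT$. We put
$\cM_\sigma=\{m:\sigma\subset BT_m\}$, so that $\cM_\sigma\subseteq\cM_\tau$ if
$\tau\le\sigma$.

The complex $BT_m$ projects onto the reduced building of $M_m$. The preimage of an
apartment is an affine space. Its facets are cut out by a locally finite family of
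hyperplanes that includes the preimages of the walls of $M_m$. For $m\in\cM_\sigma$,
the parahoric subgroup of $\bM_m$ at the image of $\sigma$ satisfies
\[M_{\sigma,m}^\circ(K)=\bM_m(K)\cap G_\sigma^\circ(K)\]
by \cite[Lemma 4.1.1]{HR}. Its reductive quotient $\sM_{\sigma,m}$ is an $F$-stable Levi
subgroup of $\sG_\sigma$. The intersection $\bP_m(K)\cap G_\sigma^\circ(K)$ reduces to a
parabolic subgroup $\sM_{\sigma,m}\sU_{\sigma,m}$. We denote by
$f_{\sigma,m}\in\Lambda\sM_{\sigma,m}^F$ the idempotent of type $\psi_m$.

\begin{Lem}\label{lemsub}
The category $\Rep_\Lambda^{\psi_m}(M_m)$ is equivalent to the category of
$M_m$-equivariant systems $(N_\sigma)_{\sigma\subset BT_m}$ such that $M_{\sigma,m}^\circ$
acts on $N_\sigma$ through $\Lambda\sM_{\sigma,m}^Ff_{\sigma,m}$ and the transition maps
are bijections $N_\sigma\to f_{\sigma,m}N_\tau$.
\end{Lem}

\begin{proof}
By Theorem \ref{thecoef}, it suffices to show that such a system descends canonically
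to the reduced building of $M_m$. For a facet $\omega$ of that building, let
$\mathcal F_\omega$ be the set of facets above it. They partition a convex set, and the
transition maps between them are bijective. So the $N_\sigma$ with
$\sigma\in\mathcal F_\omega$ form a local system on a contractible space, and are
canonically identified with one module $N_\omega$.

Let $\omega'\le\omega$ and $\sigma'\in\mathcal F_{\omega'}$. The facets
$\sigma\in\mathcal F_\omega$ with $\sigma\ge\sigma'$ are those that meet a small ball
around a point of $\sigma'$. This ball meets the preimage of $\omega$ in a non-empty
convex set, so all these $\sigma$ define the same map $N_\omega\to N_{\omega'}$. The map
does not change if $\sigma'$ is replaced by one of its faces in $\mathcal F_{\omega'}$.
By connectedness it is independent of $\sigma'$. Transitivity follows by lifting a
chain $\omega''\le\omega'\le\omega$, starting from its smallest member.
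\end{proof}

\begin{Lem}\label{lemtrans}
Let $m,m'\in\cM_\sigma$. Let $(\sT,\theta)$ and $(\sT',\theta')$ be rational pairs of
$\sM_{\sigma,m}$ and $\sM_{\sigma,m'}$, of types $\psi_m$ and $\psi_{m'}$. Suppose that
$y\in\sG_\sigma$ carries the first to the second and that
$y^{-1}F(y)\in\sM_{\sigma,m}$. Then $y$ has a lift $g\in G_\sigma^\circ(K)$ with $gm=m'$,
and we can take $g\in G_\sigma^\circ$ if $F(y)=y$. In particular, if $m=m'$ then
$y\in\sM_{\sigma,m}$.
\end{Lem}

\begin{proof}
Lift the tori to $k$-tori $\bS\subseteq\bM_m$ and $\bS'\subseteq\bM_{m'}$. By
\ref{seclift} there is a lift $g$ of $y$ with $g\bS g^{-1}=\bS'$, which is rational if
$y$ is. The element $g^{-1}F(g)$ normalizes $\bS$ and acts on it through the Weyl group
of $\sM_{\sigma,m}$. Hence it lies in $\bM_m(K)$, and $gm\in\cM$. The rational pair
$(\bS',\theta')$ belongs to both $gm$ and $m'$, so $gm=m'$ by (R2).
\end{proof}

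\subsection{The Morita equivalence at a facet}

We need three results on finite groups. Let $\sL\sU\subseteq\sH$ be as in the
Notations. Let $f\in\Lambda\sL^F$ be a sum of Brou\'e--Michel idempotents, and consider
the rational pairs $(\sT,\theta)$ of $\sL$, with $\theta$ of order prime to $\ell$, in
the corresponding series. Write $e_\theta$ for the block of $\Lambda\sT^F$ containing
$\theta$.
\begin{enumerate}
\item[(F1)] The module $\Lambda\sL^Ff$ lies in the thick subcategory generated by the
complexes $R\Gamma_c(Y_\sN)e_\theta$, where $\sT\sN$ runs over the Borel subgroups of
$\sL$ containing these tori \cite[Thm.~A$'$]{BR}.
\item[(F2)] Suppose that, for these pairs, each root $a$ of $\sH$ with
$\theta\circ a^\vee=1$ is a root of $\sL$. Then $H_c(Y_\sU)f$ is concentrated in degree
$\dim Y_\sU$ and is free over $\Lambda$ \cite[Thm.~11.7]{BR}. As $R\Gamma_c(Y_\sU)$ is
perfect on each side, this bimodule is then projective on each side.
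\item[(F3)] A bimodule between two sums of blocks that is finitely generated and
projective on each side, and induces a bijection on irreducible characters, induces a
Morita equivalence \cite{Bro}, \cite[Thm.~9.18]{CE}.
\end{enumerate}

For $m\in\cM_\sigma$, let $Y_{\sigma,m}$ be the variety $Y_{\sU_{\sigma,m}}$ of
$\sG_\sigma$, and put
\[B_{\sigma,m}=H_c(Y_{\sigma,m})f_{\sigma,m}.\]
Conjugation by $g\in G$ gives isomorphisms $B_{\sigma,m}\to B_{g\sigma,gm}$.

\begin{Pro}\label{promorita}
There are central idempotents $e_{\sigma,m}\in\Lambda\sG_\sigma^F$, possibly zero, with
the following properties.
\begin{enumerate}
\item $B_{\sigma,m}$ induces a Morita equivalence between
$\Lambda\sM_{\sigma,m}^Ff_{\sigma,m}$ and $\Lambda\sG_\sigma^Fe_{\sigma,m}$.
\item $ge_{\sigma,m}g^{-1}=e_{g\sigma,gm}$ for $g\in G$, and
$e_{\sigma,\phi}=\sum_{m\in G_\sigma^\circ\backslash\cM_\sigma}e_{\sigma,m}$ is a sum of
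orthogonal idempotents.
\item $e_{\tau,m}e_{\sigma,m}=e_{\sigma,m}$ if $\tau\le\sigma$.
\end{enumerate}
\end{Pro}

\begin{proof}
(1) Write $\sH=\sG_\sigma$, $\sL=\sM_{\sigma,m}$, $f=f_{\sigma,m}$ and $B=B_{\sigma,m}$.
By (R1), fact (F2) applies. So the map $R=\pm R_\sL^\sH$ induced by $B$ sends each
irreducible character $\chi$ in $f$ to a true character. Its degree is $c\chi(1)$,
where $c$ is the prime-to-$p$ part of $[\sH^F:\sL^F]$.

We adapt Lusztig's classical argument. By \cite[6.8]{DL}, the product
$\langle R_\sT^\sH\theta,R_{\sT'}^\sH\theta'\rangle$ is $|\sT^F|^{-1}$ times the number of
$y\in\sH^F$ that carry $(\sT,\theta)$ to $(\sT',\theta')$. If both pairs have type
$\psi_m$ in $\sL$, all such $y$ lie in $\sL^F$, by Lemma \ref{lemtrans}. Hence $R$ is an
isometry on the span of the $R_\sT^\sL\theta$ of type $\psi_m$. This span contains the
character $\varrho=\sum_\chi\chi(1)\chi$ of $\Ql\sL^Ff$. Therefore
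\[\sum_{\chi,\chi'}\chi(1)\chi'(1)\langle R\chi,R\chi'\rangle=\sum_\chi\chi(1)^2.\]
As the $R\chi$ are non-zero true characters, they must be irreducible and distinct. The
idempotent that selects them is
\[e_{\sigma,m}=\frac{c}{|\sH^F|}\sum_{h\in\sH^F}\operatorname{tr}(h^{-1}\mid B)\,h .\]
Here $h^{-1}$ acts as an endomorphism of a projective $\Lambda\sL^F$-module, so its trace
is divisible by $|\sL^F|$. Hence $e_{\sigma,m}$ is integral, and (F3) applies.

(2) Equivariance is clear. In particular $e_{\sigma,m}$ depends only on the
$G_\sigma^\circ$-orbit of $m$. If $m'$ is in another orbit, then Lemma \ref{lemtrans} and
\cite[6.8]{DL} give $\langle R\varrho,R'\varrho'\rangle=0$, where primes refer to $m'$.
So $e_{\sigma,m}e_{\sigma,m'}=0$. Since $R\varrho$ is a combination of the
$R_\sT^\sH\theta$ of type $\phi$, we have $e_{\sigma,m}e_{\sigma,\phi}=e_{\sigma,m}$.
Conversely, a rational pair $(\sT,\theta)$ of $\sH$ of type $\phi$ lifts to a pair that
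belongs to some $m$, by (R2). Then $m\in\cM_\sigma$, and all constituents of
$R_\sT^\sH\theta=R_\sL^\sH R_\sT^\sL\theta$ lie in $e_{\sigma,m}$.

(3) The character of $\Ql\sG_\sigma^Fe_{\sigma,m}$ is $cR\varrho$. It is a combination of
the $R_\sS^{\sG_\sigma}\theta$ with $(\bS,\theta)$ belonging to $m$, so we conclude as in
Lemma \ref{lemcoh}.
\end{proof}

\section{Passing from one facet to another}

This section contains the main step, which is the construction of transitive maps
$B_{\sigma,m}\to B_{\tau,m}$ for $\tau\le\sigma$.

\subsection{A lemma of Deligne and Lusztig}

We need an integral and slightly sharper form of the argument in \cite[6.6, 6.7]{DL}.
Refinements of this kind go back to \cite{BR}.

Let $\sT\sN$ and $\sT'\sN'$ be Borel subgroups of $\sH$, with $\sT$ and $\sT'$ $F$-stable.
The variety $\sH^F\backslash(Y_{\sN'}\times Y_\sN)$ is stratified by the subvarieties
$\Sigma_y$ on which $g'^{-1}g\in\sN'y\sT\sN$, where $y\sT y^{-1}=\sT'$.

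\begin{Lem}\label{lemDL}
Let $\theta$ and $\theta'$ be characters of $\sT^F$ and $\sT'^F$ of order prime to $\ell$.
Suppose that $H_c(\Sigma_y)(e_{\theta'^{-1}}\otimes e_\theta)\ne0$. Then $y$ carries
$(\sT,\theta)$ to $(\sT',\theta')$. Moreover, the class of $y^{-1}F(y)$ in the Weyl group
is a product of reflections in roots $a$ such that $\theta\circ a^\vee=1$.
\end{Lem}

\begin{proof}
Replace $Y_\sN$ by $\{g\in\sH:g^{-1}F(g)\in F(\sN)\}$, which is a torsor over it under a
connected unipotent group, and do the same for $Y_{\sN'}$. This only shifts the
cohomology. With $x=g^{-1}F(g)$, $x'=g'^{-1}F(g')$ and $z=g'^{-1}g$, the quotient by
$\sH^F$ becomes
\begin{equation}\label{eqsigma}
\{(x',x,z)\in F(\sN')\times F(\sN)\times\sH\ :\ x'F(z)=zx\}.
\end{equation}
On the stratum of $y$, choose a decomposition $z=n'vn$ with $n'\in\sN'$, $v\in y\sT$ and
$n\in\sN$. These choices form a further affine space bundle. After absorbing $F(n')$ in
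$x'$ and $F(n)$ in $x$, the equation reads $x'F(v)=n'vnx$.

An element $(t',t)$ acts by $v\mapsto t'^{-1}vt$, conjugating $x',n'$ by $t'^{-1}$ and
$x,n$ by $t^{-1}$. These formulas preserve the equation for all
$(t',t)\in\sT'\times\sT$ such that
\[t'F(t')^{-1}=F(y)\,tF(t)^{-1}F(y)^{-1}.\]
Let $r$ be sufficiently divisible, and put $\nu(t)=tF(t)\cdots F^{r-1}(t)$. The elements
$(\nu(F(y)tF(y)^{-1}),\nu(t))$ with $t\in\sT$ satisfy this condition. They form a connected
group, which therefore acts trivially on cohomology. Taking $t\in\sT^{F^r}$, we see that
$F(y)$ carries $\theta$ to $\theta'$. So does $y$, since both pairs are rational.

Now embed $\sH$ in a group $\widetilde\sH$ with connected centre and the same derived group.
In \eqref{eqsigma} for $\widetilde\sH$, the image of $z$ in $\widetilde\sH/\sH$ is $F$-fixed.
So the variety for $\sH$ is open and closed in the variety for $\widetilde\sH$. Hence the
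hypothesis holds in $\widetilde\sH$ for some extensions $\tilde\theta,\tilde\theta'$ of order
prime to $\ell$. By the first part, $y^{-1}F(y)$ fixes $\tilde\theta$. As the centre is
connected, the stabilizer of $\tilde\theta$ is generated by the stated reflections
\cite[5.13]{DL}.
\end{proof}

\subsection{A stratification}

Fix $\tau\le\sigma$ and $m\in\cM_\sigma$. We drop $m$ from $Y_{\sigma,m}$, $B_{\sigma,m}$,
$f_{\sigma,m}$, $\sM_{\sigma,m}$ and $\sU_{\sigma,m}$, and we write
\[\sH=\sG_\tau,\qquad \sL=\sM_\tau,\qquad \sU=\sU_\tau,\qquad \sP=\sL\sU .\]
Let $\sQ$ be the image of $G_\sigma^\circ(K)$ in $\sH$, and $\sV$ its unipotent radical. Then
$\sQ\cap\sL$ is an $F$-stable parabolic subgroup of $\sL$. The images of $\sQ\cap\sL$ and
$\sQ\cap\sU$ in $\sQ/\sV=\sG_\sigma$ are $\sM_\sigma$ and $\sU_\sigma$.

We stratify $Y_\tau$ by the preimages $Y_O$ of the $\sQ$-orbits $O$ in $\sH/\sP$. Such
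decompositions are studied in \cite{Dud}. Let $O_1=\sQ\sP/\sP$, and put
\[Y_{\sigma\tau}=Y_\tau\cap(\sQ\sU/\sU).\]

\begin{Lem}\label{lemmain}
\begin{enumerate}
\item $Y_{O_1}$ is the disjoint union of the open subvarieties $Y_{\sigma\tau}\,l$, for
$l\in(\sQ\cap\sL)^F\backslash\sL^F$.
\item The projection $\sQ\to\sG_\sigma$ induces a smooth morphism
$\pi:Y_{\sigma\tau}\to Y_\sigma$, of relative dimension $d$ say. The trace map
$(R\pi_!\Lambda)^{\sV^F}[2d]\to\Lambda$ is an isomorphism.
\end{enumerate}
\end{Lem}

\begin{proof}
We first claim that
\begin{equation}\label{eqcell}
\sQ\cap\sU\,l\,F(\sU)=\begin{cases}(\sQ\cap\sU)\,l\,F(\sQ\cap\sU)&\text{if }l\in\sQ\cap\sL,\\
\emptyset&\text{if }l\in\sL\smallsetminus\sQ.\end{cases}
\end{equation}
Let $\sU'=F(\sU)$, and let $\sU'^-$ be its opposite with respect to $\sL$. Then
$\sU l\sU'=(\sU\cap\sU'^-)l\sU'$ lies in the big cell $\sU'^-\sL\sU'$. The intersection of
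$\sQ$ with this cell is irreducible. It contains
$(\sQ\cap\sU'^-)(\sQ\cap\sL)(\sQ\cap\sU')$ as a closed subset of the same dimension, so the
two coincide. The claim follows.

(1) Let $gl\sU\in Y_{O_1}$, with $g\in\sQ$ and $l\in\sL$. Then
$g^{-1}F(g)\in\sU\,lF(l)^{-1}F(\sU)$, so $lF(l)^{-1}\in\sQ\cap\sL$ by \eqref{eqcell}. By
Lang's theorem, $l\in(\sQ\cap\sL)\sL^F$. Thus the morphism
$Y_{O_1}\to(\sQ\cap\sL)\backslash\sL$ sending $gl\sU$ to the class of $l$ takes values in the
finite set $(\sQ\cap\sL)^F\backslash\sL^F$. Its fibres are the $Y_{\sigma\tau}l$.

(2) By \eqref{eqcell}, $Y_{\sigma\tau}$ is the set of $g\in\sQ/(\sQ\cap\sU)$ such that
$g^{-1}F(g)\in(\sQ\cap\sU)F(\sQ\cap\sU)$. So $\pi$ is well defined. Put
\[X=\{g\in\sQ:g^{-1}F(g)\in F(\sQ\cap\sU)\},\qquad
X_\sigma=\{g\in\sG_\sigma:g^{-1}F(g)\in F(\sU_\sigma)\}.\]
The maps $X\to Y_{\sigma\tau}$ and $X_\sigma\to Y_\sigma$ are torsors under connected unipotent
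groups, so their trace maps are isomorphisms. The map $g\mapsto(g\sV,g^{-1}F(g))$ from
$\sV^F\backslash X$ to $X_\sigma\times_{F(\sU_\sigma)}F(\sQ\cap\sU)$ is a morphism of
$\sG_\sigma^F$-torsors over $F(\sQ\cap\sU)$, hence an isomorphism. So $X\to X_\sigma$ is a
torsor under the $p$-group $\sV^F$ followed by a torsor under the connected unipotent group
$\sV\cap F(\sU)$. It is therefore smooth, and its trace map is an isomorphism on
$\sV^F$-invariants. The same follows for $\pi$, because trace maps are compatible with
composition.
\end{proof}

For a locally closed subset $D\subseteq Y_\sigma$, we denote the inverse of the trace map by
\[\pi^\sharp:H_c(D)\overset{\sim}{\longrightarrow}H_c(\pi^{-1}D)^{\sV^F}.\]
It comes from an isomorphism of complexes on $Y_\sigma$. It therefore commutes with
restriction to closed subsets and with extension by zero from open subsets.

\begin{Lem}\label{lemvan}
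If $O\ne O_1$, then $e_{\sigma,m}H_c(Y_O)f_\tau=0$.
\end{Lem}

\begin{proof}
We have to show that the complex
\[e_{\sigma,m}\Lambda\sG_\sigma^F\otimes^{\mathbb L}_{\Lambda\sQ^F}R\Gamma_c(Y_O)
\otimes^{\mathbb L}_{\Lambda\sL^F}\Lambda\sL^Ff_\tau\]
vanishes. By (F1), we may replace the last factor by $R\Gamma_c(Y_{\sN_\sL})e_\theta$, where
$(\sT,\theta)$ has type $\psi_m$ in $\sL$ and $\sT\sN_\sL$ is a Borel subgroup of $\sL$. Put
$\sN=\sN_\sL\sU$. Since $Y_\tau\times^{\sL^F}Y_{\sN_\sL}=Y_\sN$, the last two factors become
$R\Gamma_c(Y_{\sN,O})e_\theta$, where $Y_{\sN,O}$ is the part of $Y_\sN$ above $O$.

Turn the first factor into a left module by means of $g\mapsto g^{-1}$. The parameter
$\psi^{-1}$ is also $\bG$-regular. By Proposition \ref{promorita}(1) for $\psi^{-1}$, this
module is a summand of a sum of copies of the bimodule $B_\sigma$ attached to $\psi^{-1}$. By
(F1) for $\sM_\sigma$, we may thus replace it by $R\Gamma_c(Y')e_{\theta'^{-1}}$. Here
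$(\sT',\theta')$ has type $\psi_m$ in $\sM_\sigma$, and $Y'$ is the Deligne--Lusztig variety of
a Borel subgroup of $\sG_\sigma$ containing $\sT'$.

Lifting $\sT'$ to $\bM_m$ and reducing at $\tau$, we regard $(\sT',\theta')$ as a pair of type
$\psi_m$ in $\sL$, with $\sT'\subseteq\sQ$. Let $\sT'\sN'\subseteq\sQ$ be the preimage of the
Borel subgroup above. Then $Y_{\sN'}=\sH^F\times^{\sQ^F}Y'$.

The stabilizers in $\sQ^F$ of the points of $Y'\times Y_{\sN,O}$ are $p$-groups. By the
K\"unneth formula, we are reduced to the $(e_{\theta'^{-1}}\otimes e_\theta)$-part of the
cohomology of $\sQ^F\backslash(Y'\times Y_{\sN,O})$. This variety is the union of the strata
$\Sigma_y$ of $\sH^F\backslash(Y_{\sN'}\times Y_\sN)$ with $y\sP\in O$. Suppose that one of them
contributes. By Lemma \ref{lemDL} and (R1), $y$ carries $(\sT,\theta)$ to $(\sT',\theta')$ and
$y^{-1}F(y)\in\sL$. Then $y\in\sL$ by Lemma \ref{lemtrans}, so $O=O_1$, a contradiction.
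\end{proof}

\subsection{The transition maps}

Let $C_{\sigma\tau}\subseteq Y_\tau$ be the preimage of the closure of $O_1$. It is a closed
union of strata, and it contains $Y_{\sigma\tau}$ as an open subset. We write $j_!$ for any
extension by zero.

\begin{Pro}\label{proiota}
For each $b\in B_\sigma$ there is a unique $\iota_{\sigma\tau}(b)\in e_{\sigma,m}B_\tau$ such that
\begin{equation}\label{eqiota}
\iota_{\sigma\tau}(b)|_{C_{\sigma\tau}}=j_!\pi^\sharp b .
\end{equation}
These maps have the following properties.
\begin{enumerate}
\item They are linear for $G_\sigma^\circ$ on the left and $M_{\sigma,m}^\circ$ on the right, and
they commute with conjugation by $G$.
\item For each $\Lambda\sM_\tau^Ff_\tau$-module $N$, the map
$b\otimes n\mapsto\iota_{\sigma\tau}(b)\otimes n$ is an isomorphism
\[B_\sigma\otimes_{\Lambda\sM_\sigma^F}f_\sigma N\overset{\sim}{\longrightarrow}
e_{\sigma,m}\big(B_\tau\otimes_{\Lambda\sM_\tau^F}N\big).\]
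\item If $\rho\le\tau\le\sigma$, then $\iota_{\tau\rho}\circ\iota_{\sigma\tau}=\iota_{\sigma\rho}$.
\end{enumerate}
\end{Pro}

\begin{proof}
By Lemma \ref{lemvan}, restriction and extension by zero give isomorphisms
\[e_{\sigma,m}B_\tau\overset{\sim}{\longrightarrow}e_{\sigma,m}H_c(C_{\sigma\tau})f_\tau
\overset{\sim}{\longleftarrow}e_{\sigma,m}H_c(Y_{O_1})f_\tau .\]
By Lemma \ref{lemmain}, the map $\pi^\sharp$ identifies $H_c(Y_{O_1})^{\sV^F}$ with
$H_c(Y_\sigma)\otimes_{\Lambda(\sQ\cap\sL)^F}\Lambda\sL^F$, where $(\sQ\cap\sL)^F$ acts through
$\sM_\sigma^F$. By Lemma \ref{lemcoh} for $\bM_m$, multiplying this module by $f_\tau$ gives
$B_\sigma\otimes_{\Lambda(\sQ\cap\sL)^F}\Lambda\sL^F$, on which $e_{\sigma,m}$ is the identity.
We obtain
\[B_\sigma\otimes_{\Lambda(\sQ\cap\sL)^F}\Lambda\sL^F\simeq e_{\sigma,m}B_\tau .\]
This gives existence, uniqueness and, after tensoring with $N$, property (2). Property (1)
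follows from uniqueness.

For (3) we add indices to the maps $\pi$. Let $\sQ_\sigma\subseteq\sQ_\tau$ be the parabolic
subgroups of $\sG_\rho$ defined by $\sigma$ and $\tau$. Let $\sP_\rho\subseteq\sG_\rho$ and
$\sP_\tau\subseteq\sG_\tau$ be those defined by $\bP_m$. The map
$\sQ_\tau\sP_\rho/\sP_\rho\to\sG_\tau/\sP_\tau$ is smooth, hence open. As $\sQ_\sigma$ contains the
unipotent radical of $\sQ_\tau$, the preimage of the $\sQ_\sigma$-orbit of the base point is
$\sQ_\sigma\sP_\rho/\sP_\rho$. Taking preimages under an open map commutes with taking closures.
Consequently
\[\pi_{\tau\rho}^{-1}(C_{\sigma\tau})=C_{\sigma\rho}\cap Y_{\tau\rho},\qquad
\pi_{\tau\rho}^{-1}(Y_{\sigma\tau})=Y_{\sigma\rho},\qquad
C_{\sigma\rho}\subseteq C_{\tau\rho}.\]
Moreover $\pi_{\sigma\rho}=\pi_{\sigma\tau}\circ\pi_{\tau\rho}$ on $Y_{\sigma\rho}$. The class
$\pi_{\tau\rho}^\sharp\pi_{\sigma\tau}^\sharp b$ has trace $b$. By equivariance, it is invariant
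under the rational points of the unipotent radical of $\sQ_\sigma$. So it equals
$\pi_{\sigma\rho}^\sharp b$.

Put $b'=\iota_{\sigma\tau}(b)$ and $b''=\iota_{\tau\rho}(b')$. Restricting \eqref{eqiota} for $b''$
to the closed subset $C_{\sigma\rho}$, we get
\[b''|_{C_{\sigma\rho}}
=j_!\,\pi_{\tau\rho}^\sharp\big(b'|_{C_{\sigma\tau}}\big)
=j_!\,\pi_{\tau\rho}^\sharp\,j_!\,\pi_{\sigma\tau}^\sharp b
=j_!\,\pi_{\sigma\rho}^\sharp b .\]
By (1), $b''$ lies in $e_{\sigma,m}B_\rho$. Uniqueness gives $b''=\iota_{\sigma\rho}(b)$.
\end{proof}

\section{The equivalence and its consequences}

We now glue the local equivalences, and then choose $\bM$ as small as possible.

\subsection{Construction of the equivalence}

\begin{The}\label{themain}
Let $\Lambda$ be $\Zl$ or $\Ql$, and let $\psi$ be $\bG$-regular. There is a $\Lambda$-linear
equivalence
\[\Psi:\prod_{m\in G\backslash\cM}\Rep^{\psi_m}_\Lambda(M_m)
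\overset{\sim}{\longrightarrow}\Rep^\phi_\Lambda(G).\]
If $\Lambda=\Zl$, then for $N=(N_m)$ and $\sigma\subset BT_m$ there is a natural isomorphism of
$\sG_\sigma^F$-modules
\[e_{\sigma,m}\Psi(N)\simeq B_{\sigma,m}\otimes_{\Lambda\sM_{\sigma,m}^F}f_{\sigma,m}N_m .\]
\end{The}

\begin{proof}
Suppose first that $\Lambda=\Zl$. We introduce two categories of families indexed by the couples
$(\sigma,m)$ with $m\in\cM_\sigma$. An object of $\mathcal V$ consists of the following data.
\begin{itemize}
\item Modules $V_{\sigma,m}$ over $\Lambda\sG_\sigma^Fe_{\sigma,m}$.
\item Isomorphisms $\alpha_g:V_{\sigma,m}\to V_{g\sigma,gm}$, multiplicative in $g\in G$ and
semilinear for conjugation by $g$. For $g\in M_{\sigma,m}^\circ$, we require $\alpha_g$ to be the
action of $g$ on the module $V_{\sigma,m}$.
\item Transitive $G_\sigma^\circ$-linear maps $V_{\sigma,m}\to V_{\tau,m}$ for $\tau\le\sigma$, which
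commute with the $\alpha_g$ and are bijections onto $e_{\sigma,m}V_{\tau,m}$.
\end{itemize}
The category $\mathcal N$ is defined in the same way, with $\sM_{\sigma,m}$, $f_{\sigma,m}$ and
$M_{\sigma,m}^\circ$ in place of $\sG_\sigma$, $e_{\sigma,m}$ and $G_\sigma^\circ$. The stabilizer of
$m$ is $M_m$, so Lemma \ref{lemsub} identifies $\mathcal N$ with the source of $\Psi$.

\medskip
\emph{Step 1: $\mathcal N\simeq\mathcal V$.}
Given an object of $\mathcal N$ with transition maps $i_{\sigma\tau}$, put
$V_{\sigma,m}=B_{\sigma,m}\otimes N_{\sigma,m}$. Let $g\in G$ act by conjugation on the first factor
and by $\alpha_g$ on the second. For $g\in M_{\sigma,m}^\circ$ this sends $b\otimes n$ to
$gbg^{-1}\otimes gn=gb\otimes n$, as required. Take $\iota_{\sigma\tau}\otimes i_{\sigma\tau}$ as
transition maps. By Proposition \ref{proiota}, we obtain an object of $\mathcal V$.

Each functor $B_{\sigma,m}\otimes-$ is an equivalence. So for any object of $\mathcal V$ we can write
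$V_{\sigma,m}=B_{\sigma,m}\otimes N_{\sigma,m}$, and each $\alpha_g$ comes from a unique semilinear
isomorphism of the $N_{\sigma,m}$. By Proposition \ref{proiota}(2), each transition map equals
$\iota_{\sigma\tau}\otimes i_{\sigma\tau}$ for a unique isomorphism
$i_{\sigma\tau}:N_{\sigma,m}\to f_{\sigma,m}N_{\tau,m}$. Uniqueness, together with Proposition
\ref{proiota}(1) and (3), shows that these maps satisfy the axioms of $\mathcal N$. The same argument
applies to morphisms, so our functor is an equivalence.

\medskip
\emph{Step 2: $\Coef^\phi(G)\simeq\mathcal V$.}
By Proposition \ref{promorita}(2) and (3), an object of $\Coef^\phi(G)$ gives the object
$(e_{\sigma,m}V_\sigma)$ of $\mathcal V$.

Conversely, take an object of $\mathcal V$. For $h\in G_\sigma^\circ$, put
\[c_h=h^{-1}\circ\alpha_h:V_{\sigma,m}\to V_{\sigma,hm},\]
where $h^{-1}$ acts through the module structure. These maps are $\sG_\sigma^F$-linear, and
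$c_{h'}c_h=c_{h'h}$. If $hm=m$, then $h\in M_{\sigma,m}^\circ$ and $c_h$ is the identity. So the $c_h$
canonically identify the modules $V_{\sigma,m}$ along each $G_\sigma^\circ$-orbit, and we may put
\[V_\sigma=\bigoplus_{m\in G_\sigma^\circ\backslash\cM_\sigma}V_{\sigma,m}.\]
We have $\alpha_gc_h=c_{ghg^{-1}}\alpha_g$, and the transition maps from $\sigma$ commute with $c_h$
for $h\in G_\sigma^\circ$. Thus $(V_\sigma)$ is an equivariant coefficient system, on which
$G_\sigma^\circ$ acts through the given module structure.

By Proposition \ref{promorita}(2) and (3), $e_{\sigma,m}V_\tau=e_{\sigma,m}V_{\tau,m}$. So the map
$V_\sigma\to V_\tau$ is a bijection onto
\[\bigoplus_{m\in G_\sigma^\circ\backslash\cM_\sigma}e_{\sigma,m}V_\tau
=e_{\sigma,\phi}V_\tau=e_\sigma^+V_\tau ,\]
where the last equality is Lemma \ref{lemcoh}. Hence $(V_\sigma)$ lies in $\Coef^\phi(G)$. The two
constructions are quasi-inverse, and Theorem \ref{thecoef} finishes the case $\Lambda=\Zl$.

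\medskip
Now let $\Lambda=\Ql$. Choose a prime $r\ne p$ that divides neither the order of $s$, for
$(\bS,s)\in\psi$, nor any $|\sG_\sigma^F|$. Choose a field isomorphism
$\Ql\simeq\overline{\mathbb Q}_r$. The types over $\overline{\mathbb Z}_r$ and over
$\overline{\mathbb Q}_r$ then coincide, and Deligne--Lusztig characters do not depend on the auxiliary
prime. It remains to restrict the equivalence over $\overline{\mathbb Z}_r$ to the objects on which $r$
is invertible.
\end{proof}

By Frobenius reciprocity and Yoneda's lemma, the last formula of the theorem gives
\[\Psi\big(\ind_{M_{\sigma,m}^\circ}^{M_m}E\big)\simeq
\ind_{G_\sigma^\circ}^{G}\big(B_{\sigma,m}\otimes E\big)\]
for every $\Zl\sM_{\sigma,m}^Ff_{\sigma,m}$-module $E$, where $\ind$ denotes compact induction. In
particular, these two representations have isomorphic Hecke algebras over $\Zl$.

\subsection{Reduction to quasi-isolated and unipotent parameters}

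We call $\phi$ \emph{quasi-isolated} if, for $(\bS,s)\in\phi$, the largest subtorus of $\bS$ fixed by
$W_s$ is central in $\bG$.

\begin{Cor}\label{corqi}
Every non-zero $\Rep^\phi_\Lambda(G)$ is equivalent to a product of categories
$\Rep^{\psi_m}_\Lambda(M_m)$, where the $\bM_m$ are unramified twisted Levi subgroups and the $\psi_m$
are quasi-isolated.
\end{Cor}

\begin{proof}
Some $e_{\sigma,\phi}$ is non-zero, so $\phi$ contains a rational pair $(\bS,s)$. The largest subtorus
of $\bS$ fixed by $W_s$ is defined over $k$. Let $\bM$ be its centralizer, and let $\psi$ be the
$\bM(K)$-orbit of $(\bS,s)$. Then $W_s\subseteq W_{\bM}$ and $\psi$ is quasi-isolated. Apply Lemma
\ref{lemreg} and Theorem \ref{themain}.
\end{proof}

\begin{Cor}\label{coruni}
Suppose that $\bG$ is $K$-split, that $C_{\hG}(\phi)$ is a Levi subgroup of $\hG$, and that
$\Rep^\phi_\Lambda(G)\ne0$. Then there is an unramified twisted Levi subgroup $\bM$, dual to
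$C_{\hG}(\phi)$, such that
\[\Rep^\phi_\Lambda(G)\simeq\prod_{m\in\ker(H^1(k,\bM)\to H^1(k,\bG))}\Rep^1_\Lambda(M_m).\]
\end{Cor}

\begin{proof}
Take $\bM$ as in the previous proof. By hypothesis, the roots $a$ with $s\circ a^\vee=1$ form a Levi
subsystem with Weyl group $W_s$. They are therefore exactly the roots of $\bM$.

Fix $m$, and choose an extension $1\to\mathbf Z\to\widetilde\bM\to\bM_m\to1$ in which $\mathbf Z$ is a
central, unramified, induced torus and $\widetilde\bM_{\rm der}$ is simply connected. The torus
$\mathbf C=\widetilde\bM/\widetilde\bM_{\rm der}$ is unramified. For a pair in $\psi_m$, the pull-back of
its character to $\widetilde\bM$ is trivial on coroots. It thus comes from an element of $D(\mathbf C)$.
This element does not depend on the pair, so it is fixed by $F$. It is therefore a depth zero character
of $\mathbf C(\mathfrak o_k)$, where $\mathfrak o_k$ is the ring of integers of $k$.

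A uniformizer gives a decomposition $\mathbf C(k)=\mathbf C(\mathfrak o_k)\times X_*(\mathbf C)^F$, and we
extend the character trivially on the second factor. The analogous decomposition of $\mathbf Z(k)$ shows
that the resulting character of $\widetilde\bM(k)$ is trivial on $\mathbf Z(k)$. It descends to a character
$\chi:M_m\to\Lambda^\times$ of finite order prime to $p$. For each rational pair $(\bS',s')\in\psi_m$, and
more generally for each maximal unramified torus $\bS'$ of $\bM_m$, the restriction of $\chi$ to
$\bS'(\mathfrak o_k)$ is the unique $s'$ such that $(\bS',s')\in\psi_m$. Since
$\chi\cdot R_\sT\theta=R_\sT(\chi\theta)$, twisting by $\chi$ identifies $\Rep^1_\Lambda(M_m)$ with
$\Rep^{\psi_m}_\Lambda(M_m)$.
\end{proof}

Centralizers of semisimple elements of $GL_n$ are Levi subgroups. So are centralizers of elements of odd
order in a complex symplectic or special orthogonal group. A parameter in $\Phi_{\Zl}(\bG)$ has order
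prime to $p\ell$, hence odd order if $p=2$ or $\ell=2$. This proves the last part of the corollary in the
introduction.

Finally, the absence of a ramification hypothesis lets us leave depth zero.

\begin{Cor}
Suppose that $\bG$ is tamely ramified and that $p$ does not divide the order of its absolute Weyl group.
Then the category of all smooth $\Lambda G$-modules is equivalent to a product of categories
$\Rep^\psi_\Lambda(M)$, where $\bM$ is a twisted Levi subgroup and $\psi$ is a quasi-isolated tame
parameter.
\end{Cor}

\begin{proof}
By the main result of \cite{DF}, this category is equivalent to a product of depth zero categories of
tamely ramified twisted Levi subgroups. Apply Theorem \ref{thedec} and Corollary \ref{corqi} to each of
them.
\end{proof}

\appendix

\section{Tame inertial parameters of a ramified group}

We translate Definition \ref{defparam} into the language of the dual group. The group $\hG$ is taken over
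$\Ql$, with its pinned Galois action and maximal torus $\hT$. A continuous cocycle $I_k\to\hG$ is called
\emph{tame} if it is conjugate to one that is trivial on $P_k$.

\begin{Pro*}
The set $\Phi_{\Ql}(\bG)$ is in canonical bijection with the set of conjugacy classes of tame cocycles that
extend to $W_k$. If $\psi\in\Phi_{\Ql}(\bM)$ is represented by a cocycle whose centralizer in $\hG$ lies in
$\hM$, then $W_s\subseteq W_{\bM}$ for $(\bS,s)\in\psi$.
\end{Pro*}

The set $\Phi_{\Zl}(\bG)$ is the subset where $s$ has order prime to $\ell$. For $K$-split groups, it is
identified in \cite[\S3.1]{Lan18} with the set of tame parameters of the prime-to-$\ell$ inertia.

\begin{proof}
The group $\bG_K$ is quasi-split. Hence $X_*(\bS)=X^*(\hT)^{I_k}$, and $W$ is the group of $I_k$-fixed points
in the absolute Weyl group. In particular $D(\bS)=\Hom(I_k/P_k,\hT_{I_k})$, where the subscript denotes
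coinvariants and the homomorphisms are continuous.

Let $H$ and $T_H$ be the identity components of $\hG^{P_k}$ and $\hT^{P_k}$. By \cite[Prop.~4.1]{Hai}, $H$ is
reductive with maximal torus $T_H$, its Weyl group is the $P_k$-fixed part of that of $\hG$, and
$\hG^{P_k}=H\,\hT^{P_k}$. It inherits an $I_k$-stable pinning. The norm map of the finite $p$-group through
which $P_k$ acts shows that $\hT^{P_k}/T_H$ is a $p$-group, and that $T_H\to\hT_{P_k}$ is an isogeny whose kernel
is a $p$-group.

Let $\gamma$ be the automorphism of $\hG^{P_k}$ given by a generator of $I_k/P_k$. Classes of tame cocycles
correspond to $\hG^{P_k}$-classes of elements $g\gamma\in\hG^{P_k}\rtimes\langle\gamma\rangle$ of finite order prime
to $p$. The component group is a $p$-group, so we can conjugate $g$ into $H$. By \cite[6.4, 6.5]{Bor}, the
semisimple $H$-classes in $H\gamma$ are parametrized by $(T_H)_\gamma/W$. Those of order prime to $p$ come from the
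prime-to-$p$ torsion of $(T_H)_\gamma$, which maps bijectively onto that of $\hT_{I_k}$. Conjugation by $\hT^{P_k}$
does not change the image in $\hT_{I_k}$.

We obtain a bijection between tame classes and $D(\bS)/W$. It sends a cocycle with values in $T_H$ to its image in
$\Hom(I_k/P_k,\hT_{I_k})$, so it is canonical and commutes with Frobenius. A class extends to $W_k$ exactly when it
is fixed by Frobenius. This proves the first assertion.

For the second, represent $\psi$ by $t\gamma$ with $t\in T_H$, and let $w\in W_s$. Lift $w$ to a $\gamma$-fixed element
$n\in H$ that normalizes $T_H$. The elements $w(t)$ and $t$ have the same image in $\hT_{I_k}$, hence in
$(T_H)_\gamma$. So some element of $T_Hn$ centralizes $t\gamma$. By hypothesis it lies in $\hM$, and therefore
$w\in W_{\bM}$.
\end{proof}

\end{document}
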